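# Excluded minors for matroid path-width have single-exponential size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every excluded minor for the class of matroids of path-width at most $k$ has fewer than $2^{15k+20}$ elements. No representability is assumed, and the bound is optimal up to the constant in the exponent. In particular there are finitely many excluded minors, which settles a problem left open by Kanté, Kim, Kwon and Oum. The proof works for arbitrary connectivity functions. It lowers the bounds on obstructions for linear rank-width, graph path-width and cutwidth from $2^{2^{O(k^2)}}$, $2^{O(k^4)}$ and $2^{O(k^3\log k)}$ to the optimal order $2^{O(k)}$. It also shows that path-width is fixed-parameter tractable for connectivity functions given by an oracle.

## 1. Introduction

A *connectivity function* on a finite set $E$ is a symmetric submodular function $f:2^E\to\mathbb Z$ with $f(\emptyset)=0$. The *width* of an ordering of $E$ is the largest value of $f$ on a prefix. The *path-width* $\operatorname{pw}(f)$ is the least width of an ordering. The path-width of a matroid $M$ is that of
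$$\lambda_M(X)=r(X)+r(E\setminus X)-r(E).$$
The cut-rank function of a graph gives its linear rank-width, and the edge-cut function gives its cutwidth.

### Previous results

Geelen, Gerards, Robertson and Whittle [2] proved that excluded minors for matroid *branch-width* at most $k$ have $2^{O(k)}$ elements. For path-width, even finiteness was unknown. It does not follow from well-quasi-ordering, since matroids of bounded path-width contain infinite antichains [3].

For each finite field $\mathbb F$ there are finitely many $\mathbb F$-representable excluded minors [3]. Kanté, Kim, Kwon and Oum [9] bounded their size by $2^{|\mathbb F|^{O(k^2)}}$ and recorded finiteness for general matroids as open. For $k=2$, Kashyap [10] gave a partial list. Kalampakas [8] recently bounded the diameter of the 2-sum decomposition tree of an excluded minor for $k=2$ and listed the binary ones of rank at most five, noting that this gives no global bound on the number of elements.

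Path-width is fixed-parameter tractable for matroids represented over a fixed finite field [6, 1]. For general connectivity functions, and for matroids given by a rank oracle, the best algorithm we know of is Nagamochi's [13], which takes time $n^{O(k)}$. Korhonen and Oum [11] recently proved that branch-width of connectivity functions is fixed-parameter tractable.

### New results

**Theorem 1.** *Every excluded minor for the class of matroids of path-width at most $k$ has fewer than $2^{15k+20}$ elements. Some binary excluded minor has at least $2^{k+1}$ elements.*

**Theorem 2.**

*(a) Every excluded pivot-minor, and hence every excluded vertex-minor, for linear rank-width at most $k$ has fewer than $2^{15k+20}$ vertices.*

*(b) Every excluded minor for graphs of path-width at most $k$ has fewer than $(k+2)^2\,2^{15k+34}$ edges.*

*(c) Every loopless multigraph that is minimal under strong immersion subject to having cutwidth greater than $k$ has fewer than $2^{15k+20}$ vertices and fewer than $(k+1)2^{15k+20}$ edges.*

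Together with the known lower bounds, these determine the order of the largest obstruction in each case.

| Parameter | Previous upper bound | Largest obstruction | Source of lower bound |
|---|---|---|---|
| Matroid path-width | finiteness open | $2^{\Theta(k)}$ | Theorem 1 |
| Binary matroid path-width | $2^{2^{O(k^2)}}$ [9] | $2^{\Theta(k)}$ | Theorem 1 |
| Linear rank-width | $2^{2^{O(k^2)}}$ [9] | $2^{\Theta(k)}$ | [7] |
| Graph path-width | $2^{O(k^4)}$ [12] | $2^{\Theta(k)}$ | [16] |
| Cutwidth | $2^{O(k^3\log k)}$ [4] | $2^{\Theta(k)}$ | [5] |

**Theorem 3.** *Given $k$ and an oracle for a connectivity function on $n$ elements, one can find an ordering of width at most $k$, or decide that none exists, with $2^{O(k^2)}n^{O(1)}$ operations and oracle calls. In particular, path-width is fixed-parameter tractable for matroids given by a rank oracle.*

All three theorems rest on one structural result. A *reduction* of $f$ to $E'\subseteq E$ is a connectivity function $g$ on $E'$ such that $f(X)-g(X)$ is nondecreasing in $X\subseteq E'$. For example, if $N$ is a minor of $M$, then $\lambda_N$ is a reduction of $\lambda_M$ (Section 5).

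**Theorem 4.** *Let $f$ be a connectivity function on an $n$-element set $E$, with $\operatorname{pw}(f)\le w$ and $n\ge 2^{15w+5}$. Then $E$ has a partition $(L,Q,R)$ such that:*

1. *$|Q|\ge n/2^{15w+2}$ and $f(Q)\le 3w$;*
2. *$f(L)=f(R)=\min\{f(X):L\subseteq X\subseteq L\cup Q\}$;*
3. *every reduction $g$ of $f$ to $L\cup R$ with $g(L)=f(L)$ satisfies $\operatorname{pw}(g)\ge\operatorname{pw}(f)$.*

### The method

The earlier bounds [12, 4, 9] assign finitely many types to the prefixes of an ordering and use a linking theorem to remove the part between two equal types. For matroids, the count of types depends on the field. We keep the linking step but use no types.

Instead we choose a set $T$ that optimizes a trade-off between its size, its connectivity $c=f(T)$, and the extra width $x$ needed to traverse it. We show that every ordering pays the extra width $x$ on each of two end portions of $T$. At the earlier of these two moments there is room to traverse all of $T$. The middle portion of $T$ is therefore irrelevant.

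Trading size against connectivity is an idea from the work on branch-width [2, 11]. The parameter $x$ is what makes it work for orderings.

## 2. Preliminaries

A connectivity function is nonnegative and satisfies
$$f(X\cup Y)\le f(X)+f(Y)-f(X\cap Y), \tag{S}$$
$$f(X\setminus Y)\le f(X)+f(Y)-f(Y\setminus X). \tag{P}$$
Here (P) follows from symmetry and (S) applied to $X$ and $E\setminus Y$.

A reduction of a reduction is a reduction. If $g$ is a reduction of $f$ to $E'$, then $f-g$ vanishes at $\emptyset$. Hence $g\le f$ on subsets of $E'$, and
$$g(Y)=f(Y)\quad\Longrightarrow\quad g(X)=f(X)\ \text{ for all }X\subseteq Y. \tag{R}$$

For $A\subseteq B\subseteq E$, the *interval* $[A,B]$ consists of all $X$ with $A\subseteq X\subseteq B$. Let $\mu(A,B)$ be the minimum of $f$ on $[A,B]$. A set attaining it is a *minimizer* of $[A,B]$. By (S), minimizers are closed under union and intersection, so there is a smallest one and a largest one.

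A *chain from $A$ to $B$* is a sequence $A=X_0\subseteq\dots\subseteq X_p=B$ in which each step adds at most one element. Its width is $\max_s f(X_s)$. Let $\omega(A,B)$ be the least width of such a chain. Thus $\omega(A,B)\ge\mu(A,B)$ and $\operatorname{pw}(f)=\omega(\emptyset,E)$.

Part (a) of the next lemma is the uncrossing step behind Nagamochi's algorithm [13].

**Lemma 5.**

*(a) If $C$ is a minimizer of $[A,B]$, then $\omega(A,B)=\max\{\omega(A,C),\omega(C,B)\}$.*

*(b) Suppose that $f\ge\tau$ on $[A,B]$, that $Z\subseteq B\setminus A$, and that $X\in[A,B]$. Then $f(Z\cap X)$ and $f(Z\setminus X)$ are both at most $f(Z)+f(X)-\tau$.*

*Proof.* (a) Concatenating chains gives one inequality. For $X\in[A,B]$, both $f(X\cap C)$ and $f(X\cup C)$ are at least $f(C)$, so by (S) both are at most $f(X)$. Applying these two operations to an optimal chain gives the other inequality.

(b) The sets $Z\cup X$ and $X\setminus Z$ lie in $[A,B]$. Apply (S) and (P). ∎

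## 3. Stable strips

A *strip* is a triple $(T,A,B)$ with $A\subseteq B\subseteq E$ and $T\subseteq B\setminus A$. Its *potential* is
$$\Phi=f(T)+3\bigl(\omega(A,B)-\mu(A,B)\bigr),$$
and its *score* is $|T|/32^{\Phi}$. An *improvement* of it is a strip $(T',A',B')$ with $T'\subseteq T$ and a larger score. An improvement necessarily has smaller potential. A strip is *stable* if it has no improvement.

Throughout this section, $(T,A,B)$ is a stable strip of score at least $32$. Put
$$m=|T|,\qquad b=m/32,\qquad c=f(T),\qquad \theta=\mu(A,B),\qquad x=\omega(A,B)-\theta.$$
Then $\Phi=c+3x$ and $m\ge 32^{x+1}$. In particular $b\ge1$.

Call $Z\subseteq T$ *spanning* if $f\ge c$ on $[Z,T]$. Every subset of $T$ that contains a spanning set is spanning.

**Lemma 6.** *If $Z\subseteq T$ and $f(Z)<c$, then $|Z|\le b$. Hence every subset of $T$ with more than $b$ elements is spanning.*

*Proof.* Otherwise $(Z,A,B)$ is an improvement. ∎

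The next lemma says that a chain which uses less than the extra width $x$ cannot cover much of $T$.

**Lemma 7.** *Let $\tau$ be an integer, let $f\ge\tau$ on an interval $[U,V]$, and let $Z\subseteq T\cap(V\setminus U)$ satisfy $f(Z)\le c$. If $[U',V']\subseteq[U,V]$ satisfies*
$$\mu(U',V')>\tau\qquad\text{and}\qquad\omega(U',V')\le\tau+x,$$
*then $|Z\cap(V'\setminus U')|\le 2b-2$.*

*Proof.* Let $d=\mu(U',V')-\tau$, so $1\le d\le x$. Put $b_d=m/32^d$, so $32\le b_d\le b$. We prove by downward induction on $d$ that
$$|Z\cap(V'\setminus U')|\le 2b_d-2.$$

Let $C$ and $C'$ be the smallest and largest minimizers of $[U',V']$. By Lemma 5(a), each of $\omega(U',C)$, $\omega(C,C')$ and $\omega(C',V')$ is at most $\tau+x$.

Put $Z'=Z\cap(C'\setminus C)$. Two applications of Lemma 5(b) in $[U,V]$ give $f(Z')\le c+2d$. The strip $(Z',C,C')$ therefore has potential at most
$$c+2d+3(x-d)=\Phi-d.$$
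It is not an improvement, so $|Z'|\le b_d$.

Next we show that $|Z\cap(C\setminus U')|\le b_d/16$. This is clear if $C=U'$. Otherwise take a chain from $U'$ to $C$ of width at most $\tau+x$, and let $C^-$ be its last set different from $C$. Since $C$ is the smallest minimizer, $\mu(U',C^-)\ge\tau+d+1$. In particular $d<x$. Induction applied to $[U',C^-]$ gives
$$|Z\cap(C\setminus U')|\le(2b_{d+1}-2)+1\le b_d/16.$$

In the same way, $|Z\cap(V'\setminus C')|\le b_d/16$. The total is at most $9b_d/8\le 2b_d-2$. ∎

**Lemma 8.** *There is an ordering $\pi$ of $T$, divided into consecutive blocks $P_1,P_2,Q,P_3,P_4$, such that:*

*(i) $f\le c+x$ on every prefix and every suffix of $\pi$;*

*(ii) $4b<|P_i|\le 6b$ for each $i$, and $|Q|\ge 8b$;*

*(iii) $f=c$ on every nonempty union of consecutive blocks;*

*(iv) there is a set $L$ with $L\cap T=P_1\cup P_2$ such that $L$ and $L\cup Q$ are minimizers of $[A,B]$.*

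*Proof.* Let $C_0\subsetneq\dots\subsetneq C_r$ be a maximal nested family of minimizers of $[A,B]$. By Lemma 5(a), some chain from $A$ to $B$ of width $\theta+x$, without repetitions, passes through every $C_i$. Let $\pi$ be the order in which this chain adds the elements of $T$. Lemma 5(b) gives (i).

The sets $C_i$ cut $T$ into consecutive *pieces*
$$T\cap C_0,\quad T\cap(C_1\setminus C_0),\quad\dots,\quad T\cap(C_r\setminus C_{r-1}),\quad T\setminus C_r.$$
We claim that each piece has at most $2b$ elements. Take the corresponding segment of the chain and remove those of its ends that are among the $C_i$. If nothing remains, the piece has at most one element. Otherwise a chain from some $U'$ to some $V'$ remains. By maximality of the nested family, $\mu(U',V')>\theta$. Lemma 7, with $[U,V]=[A,B]$, $\tau=\theta$ and $Z=T$, gives $|T\cap(V'\setminus U')|\le 2b-2$. The piece has at most two further elements, which proves the claim.

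Form $P_1$ by taking pieces from the left until their total size exceeds $4b$, and then form $P_2$ in the same way. Form $P_4$ and then $P_3$ from the right. Let $Q$ be the rest. Since $m=32b$, this is possible and (ii) holds.

A nonempty union of consecutive blocks is cut out of $T$ by minimizers. Its value is at most $c$ by Lemma 5(b), and at least $c$ by Lemma 6. This proves (iii).

Finally, let $L$ be a set $C_i$ with $C_i\cap T=P_1\cup P_2$. By (S) and (iii),
$$f(L\cup Q)\le f(L)+f(P_1\cup P_2\cup Q)-f(P_1\cup P_2)=\theta.$$
Since $L\cup Q\in[A,B]$, this proves (iv). ∎

Put $P=P_1\cup P_2$ and $P'=P_3\cup P_4$. We now show that every ordering pays the extra width $x$ on each of these sets.

**Lemma 9.** *Let $S\in\{P,P'\}$. Every chain from $\emptyset$ to $S$ contains a set $X$ such that $X$ and $S\setminus X$ are spanning and $f(X)\ge c+x$.*

*Proof.* Let $X_0,\dots,X_p$ be the chain. Both blocks of $S$ are spanning. Name them $S_1,S_2$ so that $X_s\cap S_1$ becomes spanning no later than $X_s\cap S_2$ does. Put $Z_s=X_s\cap S_2$.

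Let $i$ be the first index for which $Z_i$ is spanning, and let $j$ be the last for which $S_2\setminus Z_j$ is spanning. By Lemma 6, $|Z_i|\le b+1$ and $|S_2\setminus Z_j|\le b+1$. Since $|S_2|>4b$,
$$|Z_j|-|Z_i|>2b-2\ge0. \tag{1}$$
Thus $i<j$. For $i\le s\le j$, the sets $X_s$, $S\setminus X_s$ and $X_s\cap S_1$ are all spanning.

Suppose that $f(X_s)<c+x$ for all these $s$. By (S),
$$f(S_1\cup Z_s)\le f(X_s)+f(S_1)-f(X_s\cap S_1)\le c+x-1\qquad(i\le s\le j). \tag{2}$$
Also $f\ge c$ on $[S_1,S]$, because $S_1$ is spanning. So Lemma 7 applies with
$$[U,V]=[S_1,S],\qquad\tau=c-1,\qquad Z=S_2, \tag{3}$$
and $[U',V']=[S_1\cup Z_i,\,S_1\cup Z_j]$. It gives $|Z_j\setminus Z_i|\le 2b-2$, contradicting (1). ∎

## 4. Inserting a strip into an ordering

The following proposition uses only the conclusions of Lemmas 8 and 9, and not stability itself. This will matter for the algorithm.

**Proposition 10.** *Suppose that a strip satisfies the conclusions of Lemmas 8 and 9. Let $g$ be a reduction of $f$ to $E'=E\setminus Q$ with $g(L)=f(L)$, and let $\sigma$ be an ordering of $E'$ of $g$-width at most $k$. Delete $P\cup P'$ from $\sigma$. Then inserting $\pi$ or its reverse, as one consecutive block at a suitable position, gives an ordering of $E$ of $f$-width at most $k$.*

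*Proof.* Put $R=E\setminus(L\cup Q)$ and $O=E\setminus T$. We have
$$g(R)=g(L)=f(L)=f(L\cup Q)=f(R).$$
Since $P\subseteq L$ and $P'\subseteq R$, (R) gives $g(P)=g(P')=c$. By symmetry of $g$ and $f$,
$$g(O\cup P)=g(P')=c=f(Q\cup P')=f(O\cup P),$$
and likewise $g(O\cup P')=f(O\cup P')$. Applying (R) again,
$$g=f\quad\text{on all subsets of }O\cup P\text{ and on all subsets of }O\cup P'. \tag{4}$$

Let $X_0,\dots,X_p$ be the prefixes of $\sigma$, and put $Y_s=E'\setminus X_s$. Apply Lemma 9 to the chains $(X_s\cap P)$ and $(X_s\cap P')$, obtaining indices $t$ and $t'$ respectively. The facts used below are unchanged if we reverse $\pi$ and exchange $P$ with $P'$. So we may assume $t\le t'$. Then:

- $P\setminus X_s$ and $P'\setminus X_s$ are spanning for $s\le t$;
- $P\cap X_s$ is spanning for $s\ge t$;
- $f(P\cap X_t)\ge c+x$.

Insert $\pi$ immediately after $W=X_t\cap O$. There are three kinds of prefix to check.

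*Before the block.* Let $s\le t$. By (4) and (P) for $g$,
$$f(X_s\setminus P')=g(X_s\setminus P')\le g(X_s)+g(P')-g(P'\setminus X_s)\le k. \tag{5}$$
Then (P) for $f$ gives
$$f(X_s\cap O)\le f(X_s\setminus P')+f(P)-f(P\setminus X_s)\le k.$$

*After the block.* Let $s\ge t$. In the same way,
$$f(Y_s\setminus P)=g(Y_s\setminus P)\le g(Y_s)+g(P)-g(P\cap X_s)\le k.$$
The set $T\setminus(Y_s\setminus P)$ contains $P$, so it is spanning. Hence
$$f\bigl((X_s\cap O)\cup T\bigr)=f(Y_s\cap O)\le f(Y_s\setminus P)+f(T)-f\bigl(T\setminus(Y_s\setminus P)\bigr)\le k.$$

*Inside the block.* By (S) and (5),
$$f(W\cup P)\le f(X_t\setminus P')+f(P)-f(X_t\cap P)\le k-x. \tag{6}$$
Let $Z$ be a prefix of $\pi$. If $Z\supseteq P$, then (S), (6) and Lemma 8(i) give
$$f(W\cup Z)\le f(W\cup P)+f(Z)-f(P)\le(k-x)+(c+x)-c=k.$$
If $Z\subseteq P$, apply (P) to $W\cup P$ and the suffix $T\setminus Z$. This gives
$$f(W\cup Z)\le f(W\cup P)+f(T\setminus Z)-f(T\setminus P)\le(k-x)+(c+x)-c=k.$$
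Thus every prefix has value at most $k$. ∎

**Proof of Theorem 4.** The strip $(E,\emptyset,E)$ has potential at most $3w$, so its score is at least $n/2^{15w}\ge32$. Choose a strip $(T,A,B)$ of maximum score. It is stable and satisfies $|T|\ge n/2^{15w}$. Since $|T|\le n$, its potential is at most $3w$.

Take $L$ and $Q$ from Lemma 8, and put $R=E\setminus(L\cup Q)$. Then $|Q|\ge|T|/4$ and $f(Q)=c\le3w$, which is assertion 1. Assertion 2 follows from Lemma 8(iv), and assertion 3 from Proposition 10. ∎

## 5. Obstructions

### Matroids: proof of Theorem 1

*Upper bound.* For $X\subseteq E-e$,
$$\lambda_M(X)-\lambda_{M\setminus e}(X)=\bigl[r(E\setminus X)-r((E\setminus X)-e)\bigr]-\bigl[r(E)-r(E-e)\bigr].$$
This is at most $1$, and it is nondecreasing in $X$ by submodularity of $r$. So deletion gives a reduction. Since $\lambda_M=\lambda_{M^*}$, so does contraction, and hence so does every minor.

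Let $M$ be an excluded minor for path-width at most $k$. Appending $e$ to an optimal ordering of $M\setminus e$ shows that $M$ has path-width $k+1$. Suppose that $|E(M)|\ge2^{15k+20}$, and apply Theorem 4 with $w=k+1$.

Tutte's linking theorem [17] states that, for disjoint $L,R\subseteq E(M)$, there is a minor $N$ on $L\cup R$ with
$$\lambda_N(L)=\min\{\lambda_M(X):L\subseteq X\subseteq E(M)\setminus R\}.$$
For our partition, this gives $\lambda_N(L)=\lambda_M(L)$. By Theorem 4, $N$ has path-width at least $k+1$. But $Q\ne\emptyset$, so $N$ is a proper minor, a contradiction.

*Lower bound.* We use the standard argument for ternary trees. Let $F_h$ be the complete ternary tree of height $h\ge1$, and let $M_h$ be the binary matroid with fundamental graph $F_h$. Then $\lambda_{M_h}$ is the cut-rank function of $F_h$ [14]. A forest has at most one perfect matching, so $\lambda_{M_h}(X)$ is the size of a largest matching between $X$ and its complement.

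We claim that $M_h$ has path-width at least $h$. This is clear for $h=1$. For $h>1$, fix an ordering. By induction, each of the three subtrees below the root contains a matching of size $h-1$ across some cut of the ordering. Take the middle one of these three cuts. The complement of its subtree is connected and has vertices on both sides of that cut. It supplies one more matching edge, proving the claim.

So $M_{k+1}$ has a minor $N$ that is an excluded minor for path-width at most $k$. Build $V(F_{k+1})$ from singletons by binary unions: at each internal vertex, first unite its three child subtrees one at a time, and then add the vertex. Every set formed has connectivity at most $1$. Restricting to $E(N)$ gives a rooted binary tree with leaf set $E(N)$ in which the leaves below any node form a set with $\lambda_N\le1$.

List these leaves depth-first, always visiting the child with more leaves first. A root-to-leaf path enters a second child at most $\log_2|E(N)|$ times. So every proper prefix is a union of at most $\log_2|E(N)|$ sets with $\lambda_N\le1$. It follows that $k+1\le\log_2|E(N)|$. ∎

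### Linear rank-width: proof of Theorem 2(a)

The cut-rank $\rho_G(X)$ is the binary rank of the submatrix of the adjacency matrix with rows $X$ and columns $V(G)\setminus X$. It is invariant under pivoting [14].

For $v\notin X$, the difference $\rho_G(X)-\rho_{G-v}(X)$ is $0$ if column $v$ of this submatrix is spanned by the other columns, and $1$ otherwise. Shrinking $X$ removes rows and adds columns, so it preserves being spanned. Hence every pivot-minor gives a reduction. As for matroids, an excluded pivot-minor has linear rank-width $k+1$.

Oum's linking theorem [14] states that, for disjoint $L,R\subseteq V(G)$, there is a pivot-minor $H$ on $L\cup R$ with
$$\rho_H(L)=\min\{\rho_G(X):L\subseteq X\subseteq V(G)\setminus R\}.$$
The upper-bound proof for matroids now applies with this theorem in place of Tutte's. ∎

### Graph path-width: proof of Theorem 2(b)

Let $H$ be a multigraph, with loops allowed. The *boundary* of $X\subseteq E(H)$ is the set of vertices incident with an edge in $X$ and an edge outside $X$. Its size $\beta_H(X)$ is a connectivity function.

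Minors give reductions of $\beta_H$. To see this, fix an edge $e$, let $E_u$ be the set of edges other than $e$ at a vertex $u$, and let $X\subseteq E(H)-e$. Deleting $e$ lowers $\beta_H(X)$ by the number of ends $u$ of $e$ with $\emptyset\ne E_u\subseteq X$. Contracting a nonloop $e=uv$ lowers it by
$$\mathbf 1[X\text{ meets both }E_u\text{ and }E_v]+\mathbf 1[\emptyset\ne E_u\cup E_v\subseteq X].$$
Both quantities are nondecreasing in $X$.

Write $\operatorname{pw}(H)$ for the usual path-width of a graph, and $2G$ for $G$ with every edge doubled. We use two standard inequalities.

- $\operatorname{pw}(\beta_H)\le\operatorname{pw}(H)+1$. Order the edges by the first bag containing their ends. The boundary of each prefix then lies in a bag.
- $\operatorname{pw}(G)+1\le\operatorname{pw}(\beta_{2G})$ if $G$ is simple and has no isolated vertex. Indeed, the boundaries of the prefixes of any ordering of $E(2G)$ form a path-decomposition of $G$. Each vertex occurs in consecutive boundaries, and both ends of an edge lie in the boundary just after its first copy.

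Let $G$ be an excluded minor for path-width at most $k$. It is simple, has no isolated vertex, and has path-width $k+1$. Put $H=2G$ and $w=k+2$, so that $\operatorname{pw}(\beta_H)=w$.

Suppose that $|E(G)|\ge w^2\,2^{15w+4}$. Theorem 4 gives a partition $(L,Q,R)$ of $E(H)$ with $|Q|\ge8w^2$ and $\beta_H(Q)\le3w$. The set $Q$ contains both copies of some edge. Otherwise $Q$ would form a simple graph on its own boundary, giving $|Q|\le\binom{3w}{2}<8w^2$.

Put $\theta=\beta_H(L)$. Suppose that a vertex set $S$ meets all paths from $V(L)$ to $V(R)$. Let $X$ consist of $L$ and all edges with an end that is reachable from $V(L)\setminus S$ in $H-S$. Then $L\subseteq X\subseteq L\cup Q$, and the boundary of $X$ lies in $S$. Hence $|S|\ge\theta$. By Menger's theorem there are $\theta$ vertex-disjoint paths from $V(L)$ to $V(R)$. Taking them minimal, all their edges lie in $Q$.

Contract these paths and delete the rest of $Q$, obtaining $H'$. Each path becomes a distinct boundary vertex of $L$, so $\beta_{H'}(L)=\theta$. Theorem 4 gives
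$$\operatorname{pw}(H')+1\ge\operatorname{pw}(\beta_{H'})\ge k+2.$$
But the simplification of $H'$ is a minor of $G$ with fewer edges, a contradiction. ∎

### Cutwidth: proof of Theorem 2(c)

Let $G$ be a minimal multigraph as in the statement, and let $\delta_G(X)$ count the edges leaving $X\subseteq V(G)$. Deleting an edge lowers cutwidth by at most one, so $\operatorname{pw}(\delta_G)=k+1$.

Suppose that $|V(G)|\ge2^{15k+20}$, and take $(L,Q,R)$ from Theorem 4. By Menger's theorem there are $\delta_G(L)=\delta_G(R)$ edge-disjoint paths from $L$ to $R$ with interiors in $Q$. They use every edge leaving $L$ and every edge leaving $R$.

Delete $Q$, and for each path with nonempty interior add an edge joining its ends. The resulting multigraph $G'$ is strongly immersed in $G$. For $X\subseteq L\cup R$, the difference $\delta_G(X)-\delta_{G'}(X)$ is twice the number of new edges with both ends in $X$. So $\delta_{G'}$ is a reduction of $\delta_G$, and $\delta_{G'}(L)=\delta_G(L)$. By Theorem 4, $G'$ has cutwidth greater than $k$, a contradiction.

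Finally, every edge crosses a cut of an optimal ordering, so $|E(G)|\le(k+1)(|V(G)|-1)$. ∎

## 6. The algorithm

We count oracle calls and elementary operations on sets as steps. Submodular functions can be minimized in polynomial time [15]. So we can compute $\mu(A,B)$, the smallest and largest minimizers, and a maximal nested family of minimizers in a number of steps polynomial in $|B\setminus A|$.

We need a version of Nagamochi's algorithm [13], and include its proof.

**Lemma 11.** *Let $N\ge\max\{2,|B\setminus A|\}$ and $d\ge0$, and let $\ell\le\mu(A,B)+d$. In $N^{O(d+1)}$ steps one can find a chain from $A$ to $B$ of width at most $\ell$, or decide that none exists.*

*Proof.* Using Lemma 5(a), split the interval repeatedly at minimizers until no resulting interval $[U,V]$ has a minimizer other than $U$ or $V$. Reject if some end has value greater than $\ell$.

For each resulting interval with $|V\setminus U|\ge2$, try every choice of a first element $u$ and a different last element $v$, and recurse on $[U+u,V-v]$. This makes at most $N^2$ recursive calls. In each call $\mu$ is strictly larger, so the recursion has depth at most $d+1$. ∎

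We do not need to find a stable strip. It is enough to search for the improvements used in Section 3.

**Lemma 12.** *Let $(T,A,B)$ be a strip with score at least $32$, potential $\Phi$, and $|B|\le N$. In $N^{O(\Phi+1)}$ steps one can find either*

- *an improvement $(T',A',B')$ with $B'\subseteq B$, or*
- *an ordering $\pi$, its blocks, and a set $L$ satisfying the conclusions of Lemmas 8 and 9.*

*Proof.* We use the notation of Section 3, computing $x$ by Lemma 11. Stability was used directly only in Lemmas 6 and 7.

*Step 1: Lemma 6.* For $I\subseteq S\subseteq T$, let $\operatorname{cl}_S(I)$ be the largest minimizer of $[I,S]$. Put
$$\mathcal F(S)=\{\operatorname{cl}_S(I): I\subseteq S,\ \mu(I,S)<c\}.$$
Every member $\operatorname{cl}_S(I)$ equals $\operatorname{cl}_S(J)$ for some $J$ with $|J|<c$. To find $J$, start with $J=\emptyset$ and add an element of $I\setminus\operatorname{cl}_S(J)$ as long as one exists. Each addition strictly increases $\mu(J,S)$, which stays at most $\mu(I,S)<c$. At the end $I\subseteq\operatorname{cl}_S(J)$, and so the two closures agree.

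Thus $\mathcal F(S)$ can be listed in $N^{O(c+1)}$ steps. If some $F\in\mathcal F(T)$ has more than $b$ elements, return the improvement $(F,A,B)$. Otherwise the conclusion of Lemma 6 holds.

*Step 2: Lemma 8.* Call a choice of data satisfying the hypotheses of Lemma 7 but not its conclusion a *violation*. Given a violation, follow the recursion in the proof of Lemma 7, computing chains by Lemma 11. The recursion examines fewer than $2^x$ strips $(Z',C,C')$. One of them has $|Z'|>b_d$, and it is an improvement. So it suffices to find a violation.

Carry out the construction in the proof of Lemma 8. A piece with more than $2b$ elements gives a violation. If there is no such piece, the conclusions of Lemma 8 hold.

*Step 3: Lemma 9.* We show that if the conclusion of Lemma 9 fails, then a violation occurs in a short explicit list. In that case its proof gives $S,S_1,S_2$, sets $Z_s$, and indices $i<j$ satisfying (2). Take $[U,V]$, $\tau$ and $Z$ as in (3).

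If $c=0$, then every subset of $T$ is spanning. Hence $Z_i=\emptyset$ and $Z_j=S_2$, and $[U',V']=[S_1,S]$ is a violation.

Suppose that $c>0$. Then $\emptyset$ is not spanning, so $Z_i=Z_{i-1}+e$ and $Z_{j+1}=Z_j+e'$ for some $e,e'\in S_2$. The sets $Z_{i-1}$ and $S_2\setminus Z_{j+1}$ are not spanning.

Since $S_2$ is spanning and $f(S_2)=c$, (S) gives $f(Y\cap S_2)\le f(Y)$ for every $Y\subseteq T$. Therefore every nonspanning $I\subseteq S_2$ has $\mu(I,S_2)<c$. It follows that
$$F=\operatorname{cl}_{S_2}(Z_{i-1})\qquad\text{and}\qquad F'=\operatorname{cl}_{S_2}\bigl(S_2\setminus(Z_{j+1}\cup F)\bigr)$$
belong to $\mathcal F(S_2)$. Each has at most $b$ elements.

For $i\le s\le j$, put $W_s=S_1\cup Z_s\cup F$. The set $Z_s\cap F$ contains $Z_{i-1}$, and the set $F'\setminus W_s$ contains $S_2\setminus(Z_{j+1}\cup F)$. Since $F$ and $F'$ are minimizers, (S) and (P) give
$$f(W_s)\le f(S_1\cup Z_s)+f(F)-f(Z_s\cap F)\le c+x-1,$$
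$$f(W_s\setminus F')\le f(W_s)+f(F')-f(F'\setminus W_s)\le c+x-1.$$
The sets $W_s\setminus F'$ form a chain from
$$U'=(S_1\cup F\cup\{e\})\setminus F'\qquad\text{to}\qquad V'=\bigl((S-e')\cup F\bigr)\setminus F'. \tag{7}$$
Moreover, $V'\setminus U'$ contains $S_2\setminus(F\cup F'\cup\{e,e'\})$, which has more than $2b-2$ elements. So $[U',V']$ is a violation.

The algorithm therefore considers the four choices of $(S_1,S_2)$. For each it tests $[S_1,S]$ and all intervals of the form (7), with $F,F'\in\mathcal F(S_2)$ and $e,e'\in S_2$. There are $N^{O(c+1)}$ candidates, and Lemma 11 tests each in $N^{O(x+1)}$ steps. If none is a violation, the conclusion of Lemma 9 holds. ∎

**Proof of Theorem 3.** We use iterative compression, as in [11]. For $X\subseteq U\subseteq E$, put
$$f_U(X)=\min\{f(Y):Y\subseteq E,\ Y\cap U=X\}.$$
This is a connectivity function on $U$, and it can be evaluated in polynomial time. If $U'\subseteq U$, then $(f_U)_{U'}=f_{U'}$, and restricting an ordering from $U$ to $U'$ does not increase its width. Also $f_{U'}$ is a reduction of $f_U$, because
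$$f_U(X)-f_{U-e}(X)=\max\{0,\ f_U(X)-f_U(X+e)\} \tag{8}$$
is nondecreasing in $X\subseteq U-e$.

If $\operatorname{pw}(f)\le k$, then (P) applied to consecutive prefixes gives $f(\{e\})\le2k$ for every $e$. Reject if this fails. Otherwise, by (P), the quantity in (8) is at most $2k$.

Add the elements of $E$ one at a time, maintaining an ordering of the current set $U$ of $f_U$-width at most $k$. Appending a new element gives an ordering of width at most $w=3k$. So it suffices to solve the following problem: given an ordering of width at most $w$ for $h=f_U$, find one of width at most $k$ or conclude that $\operatorname{pw}(h)>k$. In the latter case $\operatorname{pw}(f)>k$ too.

Put $N=32^{4w+1}$. If $|U|<N$, use Lemma 11. Otherwise let $B$ consist of the first $N$ elements of the given ordering. The strip $(B,\emptyset,B)$ for $h$ has potential at most $4w$, so its score is at least $32$. Apply Lemma 12 repeatedly. Each improvement raises the score and lowers the potential. After at most $4w+1$ applications we have a strip satisfying the conclusions of Lemmas 8 and 9.

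Let $g=f_{U\setminus Q}$. This is a reduction of $h$, and $g(L)=h(L)$ by Lemma 8(iv). Solve the problem recursively for $g$, using the restricted ordering. If $\operatorname{pw}(g)>k$, then $\operatorname{pw}(h)>k$. Otherwise try all the $O(n)$ insertions described in Proposition 10. One of them has $h$-width at most $k$.

Each recursive call removes at least one element, so there are $O(n^2)$ calls in all. Each costs $N^{O(k+1)}n^{O(1)}=2^{O(k^2)}n^{O(1)}$. ∎

## 7. Remaining questions

We have not optimized the constants. They are too large to determine the excluded minors for path-width two by enumeration, so the explicit list sought in [8, 10] remains unknown. Two further questions are the correct base of the exponential in Theorem 1, and whether the factor $2^{O(k^2)}$ in Theorem 3 can be reduced to $2^{O(k)}$.
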